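\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,total={6in,9.1in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bz}{\mathbf z}

\title[Quantum ergodicity without classical ergodicity]
{Quantum ergodicity without classical ergodicity on a smooth two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the converse of the quantum ergodicity theorem fails for smooth
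closed surfaces. We construct a $C^\infty$ Riemannian metric on the two-sphere
for which every orthonormal basis of Laplace eigenfunctions is quantum ergodic,
although the geodesic flow is not ergodic. An invariant torus cuts the unit
cotangent bundle into two ergodic components, which time reversal exchanges.
The spectrum is simple, and the only isometry is the identity. The construction
starts from an explicit metric on a branched cover of the round sphere, whose
return map covers a linked twist map. A small perturbation then removes all
regions of regular motion and keeps the torus.
\end{abstract}

\maketitle

\noindent{\bf Keywords:} converse quantum ergodicity, geodesic flow, time
reversal, linked twist map, invariant cones, simple spectrum

\smallskip
\noindent{\bf 2020 Mathematics Subject Classification:} 58J51, 37D25, 53D25, 81Q50

\section{Introduction}

\subsection{Mathematical setup}
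Let $(M,g)$ be a closed connected surface with a $C^\infty$ Riemannian metric.
Let $\{\phi_j\}$ be an orthonormal basis of $L^2(M)$ with
$\Delta_g\phi_j=\lambda_j^2\phi_j$, and put
$\mathcal N(\lambda)=\#\{j:\lambda_j\le\lambda\}$. The geodesic flow $\varphi^t$
on $S^*M$ preserves the Liouville probability measure $L$. It is conjugated to
its inverse by the time reversal $\iota(x,\xi)=(x,-\xi)$. We call a function on
$S^*M$ \emph{even} or \emph{odd} according to its parity under $\iota$.

For a classical pseudodifferential operator $P$ of order zero with principal
symbol $p$, set
\begin{equation}\label{var}
\operatorname{Var}_\lambda(P)=\frac1{\mathcal N(\lambda)}\sum_{\lambda_j\le\lambda}
\Big|\langle P\phi_j,\phi_j\rangle-\int_{S^*M}p\,dL\Big|^2 .
\end{equation}
We call $\Delta_g$ \emph{quantum ergodic} if $\operatorname{Var}_\lambda(P)\to0$
for every such $P$ and every orthonormal eigenbasis. Equivalently, every
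eigenbasis has a subsequence of density one which equidistributes in $S^*M$.
Shnirelman \cite{Sh}, Zelditch \cite{Z87} and Colin de Verdi\`ere \cite{CdV}
proved that $\Delta_g$ is quantum ergodic when $\varphi^t$ is ergodic. The
\emph{converse quantum ergodicity problem} asks whether quantum ergodicity of
$\Delta_g$ forces $\varphi^t$ to be ergodic.

Our main result, Theorem~\ref{main}, answers this in the negative in dimension
two. It provides a $C^\infty$ metric on $S^2$ whose Laplacian is quantum ergodic
and whose geodesic flow has two ergodic components of measure $1/2$. The metric
has simple spectrum and no nontrivial isometry.

\subsection{Physical relevance and connection to earlier work}
Equidistribution of high energy states is commonly read as a quantum signature
of classical ergodicity. The converse problem asks whether this reading is
justified, or whether tunnelling can spread the states over regions which no
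classical trajectory connects. Zelditch poses it in \cite[Problem 5]{Z05}, in
\cite{Z09a}, and in his appendix to \cite{MO}. Ergodicity is equivalent to
quantum ergodicity together with a condition on off-diagonal matrix elements
\cite{Su,Z05}, so the question is whether that condition is redundant. Some
kinds of non-ergodicity are known to be visible in the eigenfunctions. An open
set of periodic orbits rules out quantum ergodicity \cite{MO}, and generic KAM
Hamiltonians are not quantum ergodic \cite{Go}.

The closest earlier work is that of Gutkin \cite{Gu07,Gu09}, who found
counterexamples among planar billiards. His tables are ring-shaped tracks,
bounded by two stadia, in which clockwise and anticlockwise motion never mix.
The idea of using two ergodic components exchanged by a symmetry is his. These
tables have a boundary with discontinuous curvature, and the argument in
\cite{Gu07} uses their reflection symmetries. The lack of smoothness matters.
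For smooth tables of constant width, KAM curves gather along the invariant curve
that separates the two directions \cite[\S2]{Gu07}. The same obstacle arises for
geodesic flows of surfaces, where any KAM torus of a suitable family cuts off
further invariant regions. We know of no earlier counterexample on a smooth
closed surface.

On the classical side, smooth metrics on $S^2$ with ergodic geodesic flow were
constructed by Donnay \cite{Do} and Burns--Gerber \cite{BG2}. Recently,
Liu--Liu--Ures--Zhang \cite{LLUZ} obtained positive Liouville entropy near the
round metric, and Chen--Yang \cite{CY} obtained ergodicity in positive
curvature. Here we need ergodicity on each side of an exactly invariant torus.
This property must also survive enough perturbations to make the spectrum
simple.

\subsection{Discussion of the method}
The quantum step compares matrix elements with time averages of the principal
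symbol, without assuming ergodicity. This technique appears in \cite{Su} for the
Laplacian and in \cite{ACL} for the Neumann--Poincar\'e operator. Real
eigenfunctions detect only the even part of a symbol. It therefore suffices to
find a metric with simple spectrum and two ergodic components exchanged by
$\iota$.

We first glue two rotationally symmetric discs, with slightly different axes,
into a branched cover of the round sphere. The covering lets the two discs twist
geodesics in opposite directions, so the return map covers a linked twist map of
the type studied in \cite{BE,Wo}. Metrics of revolution with prescribed twist are
classical \cite[Ch.~4]{Be}, and glued discs of revolution are also the starting
point of \cite{CY}. Outside the two twist bands all geodesics are closed. We
remove these periodic regions by a slow drift modelled on Katok's slowed-down
saddles \cite{Ka}. As in Gerber's conditional stability \cite{Ge}, the resulting
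cone condition survives small errors which vanish to finite order along finitely
many closed orbits and which preserve the torus. An approximate realization of
the drift by a metric is therefore enough, and we do not need the Nash--Moser
arguments of \cite{LLUZ,CY}.

Section~\ref{s2} constructs the unperturbed metric. Section~\ref{s3} treats the
cones and the ergodic components, and Section~\ref{s4} realizes the drift.
Section~\ref{s5} makes the spectrum simple and proves the main theorem.

\section{A branched sphere and its linked twist map}\label{s2}

\subsection{The metric}
Let $\Sph\subset\R^3$ be the unit sphere. Fix unit vectors $e_1,e_2$ at angle
$1/100$. For $q\in\Sph$ let $z_i=\langle q,e_i\rangle$, and let $\theta_i$ be the
longitude of $q$ about $e_i$.

The construction has two parameters, a number $0<\eta\le1/10$ and an odd integer
$N\ge3$. We fix $\eta$ in Lemma~\ref{twist}, independently of $N$, and then take
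$N$ large. Choose a smooth $\sigma:\R\to[0,1]$ which equals $0$ on
$(-\infty,\frac12-\eta]$, equals $1$ on $[\frac12+\eta,\infty)$, and has
$\sigma'>0$ in between. We take it convex to the left of $\frac12$ and concave to
the right, so that
\begin{equation}\label{sigma}
\min(\sigma,1-\sigma)\le\eta\,\sigma'.
\end{equation}
Choose a smooth $\chi:\R\to[0,1]$ with $\chi(z)+\chi(-z)=1$ and $\chi(z)=0$ for
$z\ge\frac15$. Put
\[
\kappa(z)=|z|\int_0^\infty\sigma'\big(\sqrt{1-z^2+t^2}\big)\,dt,\qquad -1\le z\le1 .
\]
This function is smooth, even and nonnegative. It vanishes for $|z|\le\frac45$,
and $\kappa(\pm1)=1$. Define
\[
f_1=1+(N+1)\chi-2\kappa\quad\text{on }[-1,\tfrac14],\qquad
f_2=1+(N-1)\kappa\quad\text{on }[\tfrac12,1].
\]
We require $N+2>2\max\kappa$. Then $f_1,f_2>0$ and $f_1(-1)=f_2(1)=N$.

Let $M\cong S^2$ be the $N$-fold cyclic cover of $\Sph$ branched over $-e_1$ and
$e_2$. The discs $\{z_1\le\frac14\}$ and $\{z_2\ge\frac12\}$ are disjoint. On their
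preimages $D_1,D_2$ we set
\begin{equation}\label{g0}
g_0=f_i(z_i)^2\frac{dz_i^2}{1-z_i^2}+(1-z_i^2)\,d\theta_i^2,\qquad
\theta_i\in\R/2\pi N\Z .
\end{equation}
Elsewhere $g_0$ is the lifted round metric. Since $f_i=1$ near $\partial D_i$, the
pieces fit smoothly. Near a branch point, use $\theta_i/N$ as polar angle. Then
$N^{-2}g_0$ is the round metric plus
$\big((f_i/N)^2-1\big)(1-z_i^2)^{-1}dz_i^2$, whose coefficient is smooth. So $g_0$
is a smooth metric on $M$. We write $O$ for the branch point over $e_2$.

We identify the unit cotangent bundles of all metrics on $M$ with
$Y=(T^*M\setminus0)/\R_+$. The geodesic vector field of a metric $g$ is denoted
$X_g$. We write $X=X_{g_0}$, and $\alpha$ for the contact form of $g_0$. Until
further notice $\varphi^t$ is the flow of $X$.

\subsection{The return map}
Describe an oriented great circle of $\Sph$ by its angular momentum
$n=q\times\dot q\in\Sph$, and put $c_i=\langle n,e_i\rangle$. Let $\Theta_i$ be the
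longitude of $n$ about $e_i$. We normalize $\Theta_1$ to be the value of
$\theta_1$ at which the circle crosses $\{z_1=0\}$ upwards. The sphere of great
circles has the area form
$\omega=dc_1\wedge d\Theta_1=dc_2\wedge d\Theta_2$. Define two twist maps of this
sphere by
\begin{equation}\label{T}
T_1:\Theta_1\mapsto\Theta_1+2\pi\sigma(c_1),\qquad
T_2:\Theta_2\mapsto\Theta_2-\pi(N-1)\sigma(c_2),
\end{equation}
where $T_i$ preserves $c_i$. As $N$ is odd, $T_i$ is the identity outside the band
$\mathcal B_i=\{|c_i-\frac12|\le\eta\}$.

A unit speed geodesic of \eqref{g0} satisfies
\begin{equation}\label{clairaut}
(1-z^2)\dot\theta=c,\qquad f^2\dot z^2=s^2-z^2,\qquad s=\sqrt{1-c^2},
\end{equation}
with $c$ constant. While $z$ goes from $0$ to $s$, the longitude changes by
\[
\mathcal I_c[f]=\int_0^s\frac{c\,f(z)\,dz}{(1-z^2)\sqrt{s^2-z^2}} .
\]
This is odd in $c$. For $0<c<1$ we have
\begin{equation}\label{abel}
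\mathcal I_c[1]=\frac\pi2,\qquad \mathcal I_c[\kappa]=\frac\pi2\big(1-\sigma(c)\big).
\end{equation}
Indeed, with $\rho=\sqrt{1-z^2}$ one has
$\kappa(z)=|z|\int_\rho^1 b\,\sigma'(b)(b^2-\rho^2)^{-1/2}db$. Both formulas then
follow from Fubini's theorem and the identity
\[
\int_c^b\frac{cb\,d\rho}{\rho\sqrt{(\rho^2-c^2)(b^2-\rho^2)}}=\frac\pi2 .
\]

The equator $\{z_1=0\}\subset D_1$ is a closed geodesic. Let $\Sigma\subset Y$ be
the set of directions that cross it upwards. It has coordinates
$(\theta_1,c)\in(\R/2\pi N\Z)\times(-1,1)$, and $\alpha|_\Sigma=c\,d\theta_1$.
Extend $f_1$ by $1$ to $[\frac14,1)$ and put
\[
\vartheta=\theta_1+\mathcal I_c[f_1-1].
\]
The substitution $z=s\sin t$ shows that $\vartheta$ is smooth on $\Sigma$, and
that it is smooth in $(\theta_1,s)$ up to $s=0$. Let
$n:\Sigma\to\Sph\setminus\{\pm e_1\}$ be the $N$-fold covering given by $c_1=c$
and $\Theta_1=\vartheta$. Then $d\alpha|_\Sigma=n^*\omega$.

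\begin{Lemma}\label{return}
Apart from the two orbits along the equator, every orbit of $X$ meets $\Sigma$
and returns to it. On $\{c_2\circ n>-\frac1{10}\}$ the return map $F_0$ satisfies
\[
n\circ F_0=T_1\circ T_2\circ n .
\]
On the part of this set lying over the complement of the bands, the return time
$\tau$ is locally constant.
\end{Lemma}

\begin{proof}
Consider the auxiliary surface of revolution given by the extended $f_1$. For
$z\ge0$ we have $f_1(z)+f_1(-z)=N+3-2\kappa(z)$. By \eqref{abel}, a full
oscillation on this surface with $c>0$ increases $\theta_1$, and hence
$\vartheta$, by
\begin{equation}\label{osc}
2\mathcal I_c[N+3-2\kappa]=\pi(N+1)+2\pi\sigma(c).
\end{equation}
For $-\frac12+\eta\le c<0$ the increase is $-\pi(N+1)$. So the return map of the
auxiliary surface covers $T_1$ in the range considered.

By the definition of $\vartheta$, a geodesic starting at $\bz\in\Sigma$ that
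reaches $\{z_1>\frac15\}$ enters this cap along the great circle $n(\bz)$. It can
depart from the auxiliary motion only inside $D_2$. A great circle meets each of
the two caps in at most one arc, so $D_2$ is crossed at most once before the
geodesic leaves $\{z_1>\frac15\}$.

For $c_2>0$, the crossing of $D_2$ changes $\theta_2$ by
$2(N-1)\mathcal I_{c_2}[\kappa]=\pi(N-1)(1-\sigma(c_2))$ more than on the round
sphere. For $-\frac12+\eta\le c_2<0$ the excess is $-\pi(N-1)$. Thus the geodesic
leaves along $T_2n(\bz)$, and then continues as on the auxiliary surface. If it
misses $D_2$, then $T_2n(\bz)=n(\bz)$. The cases $c=0$ and $c_2=0$ follow by
continuity. This description also shows that all non-equatorial orbits meet
$\Sigma$ and return.

Off the bands, $F_0$ is locally a translation $\theta_1\mapsto\theta_1+2\pi j$,
so it preserves $\alpha|_\Sigma$. Since
$F_0^*\alpha|_\Sigma=\alpha|_\Sigma+d\tau$, we get $d\tau=0$ there.
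\end{proof}

\subsection{The invariant torus and the equator}
The set $\{c_2\circ n=0\}$ is a circle in $\Sigma$ which avoids the bands, so it
is $F_0$-invariant. Its flow-out is an embedded torus $B\subset Y$. This torus
consists of the geodesics through $O$, and hence $\iota B=B$. The complement of
$B$ has two components $A^\pm$. The component $A^+$ is the flow-out of
$\{c_2\circ n>0\}$ together with the equatorial orbit $\gamma_0$ on which $c=1$.
Time reversal exchanges the two equatorial orbits, so $\iota A^+=A^-$.

Put $m=(N+3)/2$. Near $\gamma_0$, the functions $c$ and $\vartheta$ modulo $2\pi$
are $F_0$-invariant. We extend them to be constant along orbits.

\begin{Lemma}\label{equator}
The function $(1-c)^{m/2}\cos\vartheta$ extends smoothly across $\gamma_0$, and it
is $O(\dist(\cdot,\gamma_0)^m)$.
\end{Lemma}

\begin{proof}
Put $\zeta=f_1(z_1)\dot z_1+iz_1=se^{it}$. Then $(\theta_1,\zeta)$ are smooth
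coordinates near $\gamma_0$. By \eqref{clairaut},
\[
\dot t=\frac1{f_1},\qquad
\frac{d\theta_1}{dt}=E(\zeta):=\frac{\sqrt{1-|\zeta|^2}\,f_1(z_1)}{1-z_1^2}.
\]
By \eqref{osc}, the smooth function $E$ has mean $m$ on every small circle
$|\zeta|=s$. So the smooth function
$w(\zeta)=\frac1{2\pi}\int_0^{2\pi}u\,(E(e^{iu}\zeta)-m)\,du$ satisfies
$\partial_tw=E-m$ and has mean zero on these circles. Since $E$ is invariant under
$t\mapsto\pi-t$, we have $w=0$ at $t=\pi/2$.

The quantity $\theta_1-w-mt$ is constant along orbits. At $t=\pi/2$ the longitude
is $\vartheta+\pi/2$, so this quantity equals $\vartheta+(1-m)\pi/2$. Hence
$s^me^{-i\vartheta}$ is a constant multiple of $\zeta^me^{-i(\theta_1-w)}$.
Finally, $1-c=s^2/(1+c)$.
\end{proof}

\section{Invariant cones and ergodic components}\label{s3}

\subsection{Pillowcase coordinates}
The circles $\beta_i=\{c_i=\frac12\}$ cross transversally at two points. They cut
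the hemisphere $\{c_2>0\}$ into a lens containing $e_1$, two crescents, and an
outer annulus. Choose points $n_1,n_2$, one in each crescent, and set
\[
\mathcal D=\{c_2>0\}\setminus\{e_1,n_1,n_2\},\qquad \Sigma^\circ=n^{-1}(\mathcal D).
\]
The surface $\Sigma^\circ$ is an annulus with finitely many punctures, so it is
connected. Each of the four ends of $\mathcal D$ carries coordinates $I>0$ and
$\varpi\in\R/2\pi\Z$ with $\omega=dI\wedge d\varpi$, and an integer $\mu$:
\[
\begin{array}{l|l|c}
\text{end}&(I,\varpi)&\mu\\ \hline
c_2=0&(c_2,\Theta_2)&2\\
n_1,\ n_2&\sqrt{2I}\,e^{i\varpi}\text{ is a centred Darboux chart}&3\\
e_1&(1-c_1,-\Theta_1)&m
\end{array}
\]

Let $\mathcal P=\big((\R/4\Z)^2\setminus(2\Z/4\Z)^2\big)/\pm$ be the pillowcase with
its four corners removed. It has local coordinates $(x,y)$, defined up to
translations and a common sign. The circles $\{y=\pm1\}$ and $\{x=\pm1\}$ also
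cross at two points, and they cut $\mathcal P$ into four punctured discs. We can
therefore identify neighbourhoods of the two pairs of circles in such a way that
\begin{equation}\label{adapt}
\dist(y,4\Z)=c_1+\tfrac12\ \text{ near }\beta_1,\qquad
\dist(x,4\Z)=c_2+\tfrac12\ \text{ near }\beta_2 .
\end{equation}
To do so, use \eqref{adapt} as the definition near the two crossings, and extend
the remaining coordinate monotonically along each of the four arcs. After
replacing $x$ by $-x$ if necessary, we have
\[
\omega=\psi^{-1}\,dy\wedge dx\quad\text{with }\psi>0 .
\]
This identification does not involve $\eta$ or $N$.

\begin{Lemma}\label{twist}
If $\eta$ is small enough, then for every odd $N\ge3$ we have, in these
coordinates,
\[
DT_1=\begin{pmatrix}d_1&\nu_1\\0&1\end{pmatrix},\qquad
DT_2=\begin{pmatrix}1&0\\\nu_2&d_2\end{pmatrix},
\]
where $d_i>0$, $\nu_i\ge0$, and $\nu_i>0$ in the interior of $\mathcal B_i$.
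\end{Lemma}

\begin{proof}
Near $\beta_1$ use $x\in\R/4\Z$ and $y=c_1+\frac12$. Write $\Theta_1=\Theta(x,y)$.
Our orientation gives $\Theta_x>0$. We have $T_1(x,y)=(x',y)$ with
$\Theta(x',y)=\Theta(x,y)+2\pi\sigma$. So $\partial_xx'>0$, and
\[
\Theta_x(x',y)\,\partial_yx'=2\pi\sigma'+\Theta_y(x,y)-\Theta_y(x',y).
\]
For fixed $y$, the function $\Theta_y$ is a $2\pi$-periodic function of $\Theta$,
with a Lipschitz constant $C$ independent of $\eta$ and $N$. By \eqref{sigma}, the
last difference is at most $2\pi C\eta\sigma'$ in absolute value. The claim for
$T_1$ follows if $C\eta<1$.

Near $\beta_2$ use $x=c_2+\frac12$ and write $\Theta_2=\Theta(x,y)$. Now the
orientation gives $\Theta_y<0$. For $T_2(x,y)=(x,y')$ the same computation yields
\[
\Theta_y(x,y')\,\partial_xy'=-\pi(N-1)\sigma'\cdot(1+O(\eta)),
\]
uniformly in $N$, because $\pi(N-1)\in2\pi\Z$. Thus $\partial_xy'$ has the sign
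of $\sigma'$.
\end{proof}

We now fix $\eta$ as in the lemma, and so small that the bands avoid
$e_1,n_1,n_2$. Then we fix $N$. Near each end of $\mathcal D$ we define
coordinates, measured from the corresponding corner of $\mathcal P$, by
\begin{equation}\label{ends}
x+iy=\pm I^{\mu/4}e^{-i\varpi/2}.
\end{equation}
A direct computation gives
\begin{equation}\label{psi}
\psi=\frac\mu8\,(x^2+y^2)^{1-2/\mu}
\end{equation}
there. In particular the orientations agree. The regions on which the
identification remains to be defined are four annuli. Orientation-preserving
diffeomorphisms of the circle are isotopic to the identity, so the identification
extends to a diffeomorphism $\mathcal D\cong\mathcal P$, which we fix. The cone
field $\mathcal C=\{dx\,dy\ge0\}$ is well defined on $\mathcal D$.

\subsection{The drift}
By \eqref{psi}, near each corner $\psi$ is a nondecreasing function of $x^2+y^2$.
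Choose $\Lambda$ so that $|\psi_x|,|\psi_y|\le\Lambda\psi$ outside these
neighbourhoods. Choose a smooth, even, $2$-periodic function $G$ with $G(t)=t^2$
near $0$ and $G''>\Lambda|G'|$ for $|t|\le1-\eta/4$. Put
\[
H=G(y)-G(x).
\]
With the convention $\omega(Z_H,\cdot)=-dH$, its Hamiltonian vector field is
$Z_H=\psi G'(y)\partial_x+\psi G'(x)\partial_y$. The off-diagonal entries of
$DZ_H$ satisfy
\begin{equation}\label{offdiag}
\begin{aligned}
\partial_y\big(\psi G'(y)\big)&>0\quad\text{if }\dist(y,1+2\Z)\ge\eta/4,\\
\partial_x\big(\psi G'(x)\big)&>0\quad\text{if }\dist(x,1+2\Z)\ge\eta/4.
\end{aligned}
\end{equation}
Away from the corners this follows from the choice of $\Lambda$. Near a corner it
holds because $\psi_yG'(y)\ge0$ and $\psi_xG'(x)\ge0$. Near each end,
\eqref{ends} gives
\begin{equation}\label{Hends}
H=-I^{\mu/2}\cos\varpi,\qquad
Z_H=-I^{\mu/2-1}\Big(\sin\varpi\,\partial_{\log I}+\frac\mu2\cos\varpi\,\partial_\varpi\Big).
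\end{equation}

Let $\Gamma\subset A^+$ be the union of $\gamma_0$ and the finitely many closed
orbits through $n^{-1}\{n_1,n_2\}$. Each orbit $\gamma\subset\Gamma$ inherits the
integer $\mu\in\{3,m\}$ of its end.

For a smooth function $b$ on $Y$, let $V_b$ be the contact vector field defined by
\begin{equation}\label{contact}
\alpha(V_b)=b,\qquad d\alpha(V_b,\cdot)=(Xb)\,\alpha-db .
\end{equation}
It is linear in $b$, and $X_g=V_h$ with $h=|\xi|_g/|\xi|_{g_0}$. In particular
$X=V_1$. Use flow coordinates $(\bz,t)\mapsto\varphi^t(\bz)$, with $\bz\in\Sigma$
and $0\le t\le\tau(\bz)$. Write $V^\Sigma$ for the $\bz$-component of a vector
field $V$.

\begin{Lemma}\label{a}
There is a smooth even function $a$ on $Y$ with the following properties.
\begin{enumerate}
\item[(i)] $a=0$ on $B$, and $V_a$ is tangent to $B$.
\item[(ii)] $a=O(\dist(\cdot,\gamma)^\mu)$ along each $\gamma\subset\Gamma$.
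\item[(iii)] $\int_0^{\tau}V_a^\Sigma\,dt=n^*Z_H$ on $\Sigma^\circ$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Near the ends, $H\circ n$ is $F_0$-invariant and $\tau$ is constant. So $H\circ n$
extends to a flow-invariant function $\widetilde H$ near $B\cup\Gamma$. Near $B$
we define it on both sides by $-c_2\cos\Theta_2$. It is then smooth and vanishes
on $B$. It is even, since $n\mapsto-n$ changes the signs of $c_2$ and
$\cos\Theta_2$. Near $n_1$ and $n_2$, the function $H$ is a homogeneous cubic
polynomial in the Darboux chart. Near $\gamma_0$, Lemma~\ref{equator} applies.
Thus $\widetilde H$ is smooth and vanishes as required in (ii).

Let $\chi_0$ be a flow-invariant cutoff, depending only on $|I|$, which equals
$1$ near $B\cup\Gamma$ and is supported where $\widetilde H$ is defined. Put
$a_1=\chi_0\widetilde H/\tau$. Choose $a_2$ with compact support in
$\{\bz\in\Sigma^\circ,\ 0<t<\tau(\bz)\}$ such that
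$\int_0^\tau a_2\,dt=(1-\chi_0)H\circ n$. Set $a=a_1+a_2$ on $\overline{A^+}$ and
extend it evenly. The extension is smooth, because near $B$ it equals
$\widetilde H/\tau$.

The function $(1+a)|\xi|_{g_0}$ is constant on the Lagrangian torus
$B\subset S^*_{g_0}M$. So $V_{1+a}$, and hence $V_a$, is tangent to $B$.

In flow coordinates $\alpha=dt+\alpha|_\Sigma$, and \eqref{contact} gives
\[
d\alpha(V_b^\Sigma,\cdot)=(\partial_tb)\,\alpha|_\Sigma-d_\bz b .
\]
It follows that $\int_0^\tau V_b^\Sigma dt$ is the Hamiltonian field of
$\int_0^\tau b\,dt$ in two cases. One is when $b$ vanishes near $\Sigma$. The
other is when $\partial_tb=0$ and $\tau$ is locally constant on the support of
$b$. These cases cover $a_2$ and $a_1$, which proves (iii).
\end{proof}

\subsection{Strict invariance of the cones}
Fix $k=m+5$.

\begin{Definition}
A smooth vector field $W$ on $Y$ is \emph{$(\delta,\eps)$-admissible} if
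\[
W=X+\delta(V_a+R),
\]
where $\|R\|_{C^k}\le\eps$, the field $R$ is tangent to $B$, and
$R=O(\dist(\cdot,\gamma)^{\mu-1})$ along each $\gamma\subset\Gamma$.
\end{Definition}

Let $\widetilde{\mathcal C}$ be the pullback to $\Sigma^\circ$, by $n$, of the
cone field $(T_1)_*\mathcal C$.

\begin{Proposition}\label{cones}
There is $\eps_0>0$ with the following property. If $0<\delta,\eps\le\eps_0$ and
$W$ is $(\delta,\eps)$-admissible, then $\Sigma^\circ$ is a global section for $W$
in $A^+\setminus\Gamma$. The return map $F$ is a diffeomorphism of $\Sigma^\circ$,
and at every point $DF$ maps the nonzero vectors of $\widetilde{\mathcal C}$ into
the interior of $\widetilde{\mathcal C}$.
\end{Proposition}

\begin{proof}
\emph{Step 1: the return map.} Blow up $\overline{A^+}$ along $\Gamma$, using
polar coordinates in the normal discs. The result is a compact manifold with
boundary. Its boundary is defined by $\varrho=I$ at $B$ and by $\varrho=\sqrt I$ at
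the blown-up orbits. The closure of $\Sigma^\circ$ is a compact surface transverse
to $X$ up to the boundary. At $\gamma_0$ this holds because
$\Sigma=\{\arg\zeta=0\}$ and $\arg\zeta$ increases at the rate $1/f_1$.

By Taylor's formula, a vector field which is $O(\dist(\cdot,\gamma)^{\mu-1})$ lifts
to $\varrho^{\mu-2}$ times a field tangent to the boundary. The $C^3$ norm of the
latter is bounded by a constant times the $C^k$ norm of the original. The same
holds at $B$, with $\mu=2$, for fields tangent to $B$. This applies to $V_a$ and
to $R$. Note that $\varrho^{\mu-2}=I^{\mu/2-1}$ at every end.

For small $\delta$, the lift of $W$ is therefore tangent to the boundary and close
to $X$. So it has the same global section. Its return map is $F=F_0\circ K$, where
$K$ is obtained by solving
\[
\frac{d\bz}{dt}=\frac{\delta\,(V_a+R)^\Sigma}{1+\delta\,dt(V_a+R)}
\]
from $t=0$ until $t=\tau(\bz)$. We work in the local coordinates pulled back by
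$n$. Lemma~\ref{a}(iii) gives
\begin{equation}\label{K1}
K=\id+\delta Z_H+O\big(\delta(\eps+\delta)\big)
\end{equation}
in $C^1$ on each compact subset of $\Sigma^\circ$.

Near an end, the right side of the equation is $\delta I^{\mu/2-1}$ times a field
tangent to the boundary. The components of that field in the frame
$\partial_{\log I},\partial_\varpi$ are bounded in $C^2$, and the contribution of
$R$ to them is $O(\eps)$. Hence, in the coordinates $(\log I,\varpi)$,
\begin{equation}\label{K2}
K=\id+\delta Z_H+O\big(\delta(\eps+\delta)I^{\mu/2-1}\big),
\end{equation}
with the same bound for first derivatives, uniformly as $I\to0$.

By Lemma~\ref{return} and the definition of $\widetilde{\mathcal C}$, it remains to
show that $D(T_2KT_1)$ maps $\mathcal C$ strictly into itself.

\emph{Step 2: the ends.} Here $T_1=T_2=\id$. Put $Q=dx\,dy/(x^2+y^2)$. In the
coordinates $(\log I,\varpi)$, the coefficients of this quadratic form depend only
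on $\varpi$. Let $v$ be a null vector of $Q$ of unit length in these coordinates.
It is parallel to $\partial_x$ or $\partial_y$, so $(\mathcal L_{Z_H}Q)(v)>0$ by
\eqref{offdiag}. The homogeneity in \eqref{Hends} improves this to
$(\mathcal L_{Z_H}Q)(v)\ge c_0I^{\mu/2-1}$ with $c_0>0$. By \eqref{K2},
\[
Q(DKv)\ge\delta I^{\mu/2-1}\big(c_0-C(\eps+\delta)\big)>0
\]
if $\eps_0$ is small. Both edges of the cone move inwards, and $DK$ is close to the
identity. So the cone is mapped strictly into itself.

\emph{Step 3: the remaining compact set.} Write $DK=(k_{ij})$ at a point $\bz$.
Evaluate $DT_1$ at $T_1^{-1}\bz$ and $DT_2$ at $K\bz$. Then
\[
D(T_2KT_1)=\begin{pmatrix}
d_1k_{11}&\nu_1k_{11}+k_{12}\\
d_1(\nu_2k_{11}+d_2k_{21})&\nu_2(\nu_1k_{11}+k_{12})+d_2(\nu_1k_{21}+k_{22})
\end{pmatrix}.
\]
We have $k_{ij}=\delta_{ij}+O(\delta)$. If $\dist(y(\bz),1+2\Z)\ge\eta/4$, then
$k_{12}>0$ by \eqref{offdiag} and \eqref{K1}. Otherwise $T_1^{-1}\bz$, which has
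the same $y$, lies in the middle half of $\mathcal B_1$, where $\nu_1$ is bounded
below. In both cases $\nu_1k_{11}+k_{12}>0$ for small $\eps_0$.

In the same way, either $k_{21}>0$, or $K\bz$ lies in the middle half of
$\mathcal B_2$ and $\nu_2$ is bounded below. So $\nu_2k_{11}+d_2k_{21}>0$. The
diagonal entries are then positive as well. A matrix with positive entries maps
$\mathcal C$ strictly into itself.
\end{proof}

\subsection{Ergodicity of the two halves}
We use the criterion of Burns and Gerber \cite{BG1} in the following special case;
see also \cite[\S4]{KB}. A cone in a plane means the closed double sector between
two distinct lines.

\begin{Theorem}[Burns--Gerber]\label{BG}
Let $\varphi^t$ be the geodesic flow of a smooth closed surface, and let
$U\subset S^*M$ be an open set of full measure. Suppose that a continuous field of
cones $C(\bz)$ in the contact planes is given on $U$, and that
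$D\varphi^tC(\bz)\subset C(\varphi^t\bz)$ whenever $t\ge0$ and
$\bz,\varphi^t\bz\in U$. Suppose also that for every $\bz\in U$ there is $t>0$,
with $\varphi^t\bz\in U$, for which the nonzero vectors of $C(\bz)$ are mapped into
the interior of $C(\varphi^t\bz)$. Then the transverse Lyapunov exponents are
nonzero almost everywhere, and each connected component of $U$ lies, up to a null
set, in one ergodic component.
\end{Theorem}

\begin{Corollary}\label{halves}
Let $g$ be a smooth metric on $M$, $\Phi$ a diffeomorphism of $Y$, and $\varkappa$
a positive smooth function. Suppose that $\varkappa\,\Phi^*X_g$ is
$(\delta,\eps)$-admissible with $0<\delta,\eps\le\eps_0$, and that
$\iota\Phi(A^+)=\Phi(A^-)$. Then the ergodic components of the geodesic flow of
$g$ are $\Phi(A^+)$ and $\Phi(A^-)$. Each has measure $1/2$ and nonzero transverse
exponents.
\end{Corollary}

\begin{proof}
The torus $\Phi(B)$ is invariant, and hence so are its two sides. They have equal
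measure because $\iota$ preserves Liouville measure. Let
$U^+=\Phi\big(A^+\setminus(\Gamma\cup\Sigma^\circ)\big)$. By
Proposition~\ref{cones} it is an open set diffeomorphic to
$\Sigma^\circ\times(0,1)$, so it is connected. It has full measure in $\Phi(A^+)$.

At a point of $U^+$, transport $\Phi_*\widetilde{\mathcal C}$ by the flow from the
last crossing of the section, and project it along $X_g$ to the contact plane.
These cones are continuous and invariant, and they are strictly invariant after
one return. The closures of their complements have the same properties for the
inverse flow. Their images under $\iota$ therefore serve on $\iota U^+$. Apply
Theorem~\ref{BG} to $U=U^+\cup\iota U^+$.
\end{proof}

\section{Realization of the drift by a Riemannian metric}\label{s4}

\subsection{The linearized problem}
The next lemma uses the vertical Fourier analysis of Guillemin and Kazhdan
\cite{GK}. Related statements appear in \cite{BLP} and \cite[Lemma 3.1]{CY}.

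\begin{Lemma}\label{dense}
The functions $u+Xv$, with $u\in C^\infty(M)$ and $v\in C^\infty(Y)$ odd, are
$C^\infty$-dense among the smooth even real functions on $Y$.
\end{Lemma}

\begin{proof}
Let $\mathcal H_j$ be the space of smooth functions of Fourier degree $j$ along the
fibres of $S^*_{g_0}M$. One has $X=X_++X_-$, where
$X_\pm:\mathcal H_j\to\mathcal H_{j\pm1}$ are elliptic, $X_+^*=-X_-$, and
$\overline{X_+v}=X_-\bar v$. For $j\ge1$, the kernel of $X_-$ on $\mathcal H_j$ is
the space of holomorphic $j$-differentials, which is zero on the sphere. Hence
$X_+:\mathcal H_{j-1}\to\mathcal H_j$ is onto for $j\ge1$.

Let $b$ be a real even finite Fourier sum with top term $b_{2j}\in\mathcal H_{2j}$,
where $j\ge1$. Solve $X_+v=b_{2j}$ with $v\in\mathcal H_{2j-1}$. Then
$b-X(v+\bar v)$ is real and even, of degree at most $2j-2$. By induction $b$ has the
required form. Such finite sums are dense.
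\end{proof}

\subsection{Restoring the closed orbits and the torus}
No orbit of $\Gamma$ passes over $O$. Choose $r_0>0$ so small that the disc
$\{\dist_{g_0}(O,\cdot)\le3r_0\}$ lies in $D_2$ and misses the projection of
$\Gamma$. Put $\Omega=\{r_0\le\dist_{g_0}(O,\cdot)\le2r_0\}$. Over $\Omega$, the
torus $B$ consists of the two radial directions.

\begin{Proposition}\label{realize}
Let $\eps>0$. For all sufficiently small $\delta>0$ there are a smooth metric
$g_1$, a diffeomorphism $\Phi$ of $Y$, a positive smooth function $\varkappa$ on
$Y$, and a smooth function $r$ on $\Omega$, with the following properties.
\begin{enumerate}
\item[(i)] $\varkappa\,\Phi^*X_{g_1}$ is $(\delta,\eps)$-admissible, and
$\iota\Phi(A^+)=\Phi(A^-)$.
\item[(ii)] On $\Omega$ we have $|dr|_{g_1}=1$ and $\Delta_{g_1}r\ne0$. Over
$\Omega$, the torus $\Phi(B)$ consists of the directions $\pm dr$, and
$\Phi(\Gamma)$ has no points.
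\end{enumerate}
\end{Proposition}

\begin{proof}
Fix a large integer $l$, depending only on $m$. Each construction below loses a
fixed finite number of derivatives, and we take $l$ so large that all estimates
hold at least in $C^{k+2}$. Let $\eps'>0$ be small. By Lemma~\ref{dense}, choose
$b=u+Xv$ with $\|b-a\|_{C^l}\le\eps'$. Only after this do we choose $\delta$. The
constants in the symbols $O(\cdot)$ will not depend on $\eps'$, $u$, $v$ or
$\delta$.

\emph{Step 1: jets of the Poincar\'e maps.} For each $\gamma\subset\Gamma$ fix a
small transverse disc, with Darboux coordinates $\zeta=(\zeta_1,\zeta_2)$ for
$d\alpha$ centred on $\gamma$. For $h$ near $1$, the field $V_h$ is the Reeb field
of $\alpha/h$. So its Poincar\'e map along $\gamma$ preserves the form
$d(\alpha/h)=\rho_h\,d\zeta_1\wedge d\zeta_2$ on the disc. Let $\Pi_h$ be this map
written in the coordinates $(\zeta_1,\int_0^{\zeta_2}\rho_h\,d\zeta_2)$, in which
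it preserves the standard area.

The map $\Pi_1^{-1}\Pi_h$ is close to the identity, so it has a generating
function. Let $J(h)$ be the list, over all $\gamma$, of the Taylor coefficients of
degrees $1,\dots,\mu-1$ of these generating functions at $0$. Then
\begin{equation}\label{J}
J(h)=0\quad\Longleftrightarrow\quad
\Pi_h=\Pi_1+O(|\zeta|^{\mu-1})\ \text{ for every }\gamma .
\end{equation}
By Lemma~\ref{a}(ii) we have $J(1+\delta a)=0$, and so $dJ_1(a)=0$.

The linear map $dJ_1$ is onto, even when restricted to even functions. To see
this, take $b'$ supported in a short flow box around a piece of one orbit
$\gamma$, away from the discs, and extend it evenly. Up to sign, $dJ_1(b')$
consists of the Taylor coefficients of the integral of $b'$ across the box, and
these are arbitrary. By Lemma~\ref{dense} there are finitely many functions
$b_j=u_j+Xv_j$ such that the vectors $dJ_1(b_j)$ form a basis. We fix them
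independently of $\eps'$.

For a parameter $t=(t_j)$ put $u_t=u+\sum t_ju_j$ and $v_t=v+\sum t_jv_j$. Let
$g=(1+\delta u_t)^{-2}g_0$, and let $\Psi$ be the time $-\delta$ map of $V_{v_t}$.
This is a contact diffeomorphism, and it commutes with $\iota$ because $v_t$ is
odd. We have $X_g=V_{1+\delta u_t}$ and $[X,V_{v_t}]=V_{Xv_t}$. Therefore
\[
\Psi^*X_g=V_{h_{\delta,t}},\qquad h_{0,t}=1,\qquad
\partial_\delta h_{\delta,t}\big|_{\delta=0}=b+\sum t_jb_j .
\]
The function $\delta^{-1}J(h_{\delta,t})$ extends smoothly to $\delta=0$, where it
equals
\[
dJ_1(b-a)+\sum t_j\,dJ_1(b_j).
\]
This has a nondegenerate zero $t=O(\eps')$. By the implicit function theorem, for
small $\delta$ we can choose $t=t(\delta)$ so that $h=h_{\delta,t(\delta)}$ satisfies
\begin{equation}\label{h}
J(h)=0,\qquad \|h-1-\delta a\|_{C^l}=O(\eps'\delta).
\end{equation}
As $\delta\to0$ we have $g\to g_0$ and $\Psi\to\id$ in $C^\infty$. For small
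$\delta$, the $C^l$ norms of $g$ and $\Psi^{\pm1}$ are thus bounded independently
of $u$ and $v$.

\emph{Step 2: the torus.} Every $g_0$-geodesic leaving $O$ returns to $O$. By the
first variation formula these loops have a common length $2\ell$. Let
$C_1\subset B$ be the fibre over $O$, and let $C_2=\varphi^\ell C_1$. Both circles
are $\iota$-invariant and transverse to $X$. They cut $B$ into an outgoing cylinder
and its image under $\iota$.

Flow $\Psi(C_1)$ forwards, and $\Psi(C_2)$ backwards, by the geodesic flow of $g$,
until each has crossed $\Omega$ once. This gives two Lagrangian cylinders in
$S^*_gM$. Over $\Omega$ they are graphs of closed one-forms of unit length, close
to the outgoing radial one. The period of each form is the integral of
$\xi\cdot dx$ over the corresponding circle $\Psi(C_i)\subset S_g^*M$. This
integral is zero. Indeed, $\iota$ acts freely on the circle, so it preserves its
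orientation, while it changes the sign of $\xi\cdot dx$. The two forms are
therefore $dr_1$ and $dr_2$, and we normalize $r_1=r_2$ at one point.

The field $V_{1+\delta a}$ is tangent to $B$. By \eqref{h}, both cylinders are
$O(\eps'\delta)$-close to $\Psi(B)$. Hence $r_1-r_2=O(\eps'\delta)$. Using a fixed
cutoff, interpolate to get a function $r$ which equals $r_1$ near the inner
boundary of $\Omega$ and $r_2$ near the outer boundary. Define
\[
g_1=|dr|_g^2\,g\ \text{ on }\Omega,\qquad g_1=g\ \text{ elsewhere}.
\]
This is a smooth metric with $g_1-g=O(\eps'\delta)$ and $|dr|_{g_1}=1$.

By the Hamilton--Jacobi equation, $X_{g_1}$ is tangent to the graph of $dr$. Take
the first cylinder up to $\Omega$, this graph, and the second cylinder beyond
$\Omega$. Together with their images under $\iota$ they form a torus $B'$. It is
smooth across $\Psi(C_i)$, since near that circle it is the two-sided flow-out of
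the circle. It is invariant under $X_{g_1}$ and $\iota$, and it is
$O(\eps'\delta)$-close to $\Psi(B)$.

Choose a diffeomorphism $\Phi_1=\id+O(\eps'\delta)$, supported in a fixed small
neighbourhood of $B$, with $\Phi_1(B)=\Psi^{-1}(B')$. Then
\begin{equation}\label{W1}
W_1:=\Phi_1^*\Psi^*X_{g_1}=X+\delta V_a+O(\eps'\delta)
\end{equation}
is tangent to $B$. It equals $V_h$ on a fixed neighbourhood of $\Gamma$.

\emph{Step 3: normal form along $\Gamma$.} Near $\gamma\subset\Gamma$ take
coordinates $(t,\zeta)\in(\R/\Z)\times\R^2$ in which $\gamma=\{\zeta=0\}$ and the
disc of Step~1 is $\{t=0\}$. Let $\mathsf H^t$ and $\mathsf H_0^t$ be the holonomies
of $V_h$ and $X$ from level $0$ to level $t\in\R$. Let $\mathsf c$ be the inverse of
the coordinate change of Step~1, and put
\[
\mathsf E_t=\mathsf H^t\circ\mathsf c\circ(\mathsf H_0^t)^{-1}.
\]
The map $(t,\zeta)\mapsto(t,\mathsf E_t(\zeta))$ sends orbits of $X$ to orbits of
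$V_h$. By \eqref{J} we have $\mathsf E_{t+1}=\mathsf E_t+O(|\zeta|^{\mu-1})$. So the
Taylor polynomial $\widehat{\mathsf E}_t$ of $\mathsf E_t$ of degree $\mu-2$ at $0$
is periodic in $t$.

Put $\Phi_2(t,\zeta)=(t,\widehat{\mathsf E}_t(\zeta))$. Let $\varkappa$ be the
Taylor polynomial in $\zeta$, of degree $\mu-2$, of $dt(X)/dt(\Phi_2^*V_h)$. Then
\[
\varkappa\,\Phi_2^*V_h=X+O(|\zeta|^{\mu-1}).
\]
If $h$ is replaced by $1+\delta a$, these formulas give $\Phi_2=\id$ and
$\varkappa=1$, by Lemma~\ref{a}(ii). They depend smoothly on finitely many
derivatives of $h$. So \eqref{h} gives $\Phi_2=\id+O(\eps'\delta)$ and
$\varkappa=1+O(\eps'\delta)$. Extend $\Phi_2$ by the identity, and $\varkappa$ by
$1$, using fixed cutoffs near the orbits of $\Gamma$.

Set $\Phi=\Psi\circ\Phi_1\circ\Phi_2$. By \eqref{W1},
$\varkappa\,\Phi^*X_{g_1}=X+\delta(V_a+R)$ with $\|R\|_{C^k}=O(\eps')$. By Steps~2
and~3 and Lemma~\ref{a}, the field $R$ is tangent to $B$ and vanishes to the
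required order along $\Gamma$. So it is admissible when $\eps'$ is small. The torus
$\Phi(B)=B'$ is $\iota$-invariant and $\Phi$ is close to the identity, so $\iota$
exchanges its two sides. This proves (i).

As $\delta\to0$, $dr$ tends to the differential of the $g_0$-distance from $O$.
The Laplacian of that distance is nonzero on $\Omega$, because $1-z_2^2$ is
strictly monotone along the radii. The rest of (ii) holds by construction.
\end{proof}

\section{Simple spectrum and quantum ergodicity}\label{s5}

\subsection{Perturbations which keep the two components}
Apply Proposition~\ref{realize} with $\eps=\eps_0/2$ and a fixed small
$\delta\le\eps_0$. Fix a closed disc $\Omega'$ in the interior of $\Omega$. Let
$\mathcal G$ be the set of metrics $g$ with
\[
g^{-1}=g_1^{-1}+q,\qquad \operatorname{supp}q\subset\Omega',\qquad q(dr,dr)=0,
\qquad\|q\|_{C^{k+1}}<\eps_1,
\]
where $q$ is a smooth symmetric tensor and $\eps_1>0$ is small. This is an open
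subset of a Fr\'echet space, so it is a Baire space.

\begin{Lemma}\label{family}
If $\eps_1$ is small, then Corollary~\ref{halves} applies to every
$g\in\mathcal G$, and $\Delta_gr\neq0$ on $\Omega'$.
\end{Lemma}

\begin{proof}
Since $|dr|_g=1$, the field $X_g$ is tangent to $\Phi(B)$ over $\Omega$. It equals
$X_{g_1}$ away from the fibres over $\Omega'$, in particular near $\Phi(\Gamma)$.
Also $\|X_g-X_{g_1}\|_{C^k}=O(\eps_1)$. So $\varkappa\,\Phi^*X_g$ is
$(\delta,\eps_0)$-admissible for small $\eps_1$. The last claim follows by
continuity.
\end{proof}

The following is a version of Uhlenbeck's theorem \cite{Uh} for this restricted
family.

\begin{Lemma}\label{simple}
For a residual set of $g\in\mathcal G$, every eigenvalue of $\Delta_g$ is simple
and the only isometry of $g$ is the identity.
\end{Lemma}

\begin{proof}
For $g\in\mathcal G$, let $E_1=\nabla r$ and let $E_2$ be a unit field orthogonal to
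$E_1$ on $\Omega'$. For smooth $f$ supported in $\Omega'$, the tensors
$f\,E_1\odot E_2$ and $f\,E_2\otimes E_2$ are allowed variations of $g^{-1}$.

The set of $g$ whose first $j$ eigenvalues are simple is open. Small perturbations
do not increase multiplicities. So, to prove that this set is dense, it suffices
to show that any multiple eigenvalue $\lambda^2>0$ splits under some allowed
variation $q$. By analytic perturbation theory, the derivatives of the eigenvalue
branches along $g^{-1}+tq$ are the eigenvalues of the form
\[
\mathcal Q_q(\phi,\phi')=\int_M\Big(q(d\phi,d\phi')-\tfrac12\operatorname{tr}_gq\,
\big(\langle d\phi,d\phi'\rangle-\lambda^2\phi\phi'\big)\Big)\,d\mathrm{vol}_g
\]
on the real eigenspace. Suppose that this form is scalar for every allowed $q$.
Take real orthonormal eigenfunctions $\phi,\phi'$ and put $w=\phi+i\phi'$. The
complex bilinear extension then satisfies $\mathcal Q_q(w,w)=0$. As $f$ is
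arbitrary,
\[
(E_1w)(E_2w)=0,\qquad (E_2w)^2-(E_1w)^2+\lambda^2w^2=0\qquad\text{on }\Omega'.
\]
By unique continuation, there is a small disc on which $w$ has no zeros and one of
$E_1w$, $E_2w$ vanishes identically.

If $E_2w=0$, then $E_1w=\pm\lambda w$, so $\arg w$ is constant. A nontrivial real
combination of $\phi$ and $\phi'$ then vanishes on the disc, which contradicts
unique continuation. If $E_1w=0$, then $E_2w=\pm i\lambda w$, and so
$[E_1,E_2]w=0$. But $[E_1,E_2]=-(\operatorname{div}E_1)E_2$, and
$\operatorname{div}E_1\neq0$ by Lemma~\ref{family}. Hence $E_2w=0$ and $w=0$,
which is again a contradiction. Simple spectrum is therefore residual.

Now let $S_g$ be the scalar curvature, and let $U$ run over a countable base of
open discs in $\Omega'$. The set of $g\in\mathcal G$ such that
\[
\sup_U|\nabla^jS_g|>\sup_{M\setminus U}|\nabla^jS_g|\quad\text{for some }j
\]
is open. It is also dense. Take $j$ large, $0\ne f\in C_c^\infty(U)$, and
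$q=t^{j+1}f\cos(r/t)\,E_2\otimes E_2$. As $t\to0$, this tends to $0$ in $C^j$,
while $\sup_U|\nabla^jS|$ grows like $1/t$. If $g$ lies in all these sets, every
isometry maps some point of each $U$ into $U$. It therefore fixes the interior of
$\Omega'$ pointwise, and so it is the identity.
\end{proof}

\subsection{Variance estimate and the main theorem}
From now on $\varphi^t$ is the geodesic flow of the metric under consideration.

\begin{Proposition}\label{QE}
Let $(M,g)$ be a smooth closed surface with simple spectrum. Suppose that its
geodesic flow has exactly two ergodic components, and that $\iota$ exchanges them.
Then $\Delta_g$ is quantum ergodic.
\end{Proposition}

\begin{proof}
Since the spectrum is simple, each $\phi_j$ is a unimodular constant times a real
function. Let $P^{\mathsf T}$ be the transpose of $P$, whose principal symbol is
$p\circ\iota$. Then
$\langle P\phi_j,\phi_j\rangle=\langle P^{\mathsf T}\phi_j,\phi_j\rangle$. So we may
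replace $P$ by $\frac12(P+P^{\mathsf T})$ in \eqref{var} and subtract a constant.
We can thus assume that $p$ is even and $\int p\,dL=0$.

Put
\[
P_T=\frac1{T}\int_0^Te^{it\sqrt{\Delta_g}}Pe^{-it\sqrt{\Delta_g}}\,dt,\qquad
p_T=\frac1T\int_0^Tp\circ\varphi^t\,dt .
\]
The operators $P_T$ and $P$ have the same diagonal matrix elements. By Egorov's
theorem, $P_T$ is a pseudodifferential operator with principal symbol $p_T$. The
Cauchy--Schwarz inequality and the local Weyl law (see \cite{Z05}) give
\[
\limsup_{\lambda\to\infty}\operatorname{Var}_\lambda(P)
\le\lim_{\lambda\to\infty}\frac1{\mathcal N(\lambda)}
\sum_{\lambda_j\le\lambda}\langle P_T^*P_T\phi_j,\phi_j\rangle
=\int|p_T|^2\,dL .
\]
By the mean ergodic theorem, $p_T$ converges in $L^2$ to the function which equals,
on each ergodic component, the mean of $p$ over that component. The two means are
equal, because $p$ is even and $\iota$ exchanges the components. Their average is
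$\int p\,dL=0$, so both vanish. Letting $T\to\infty$ finishes the proof.
\end{proof}

\begin{Theorem}\label{main}
There is a $C^\infty$ Riemannian metric $g$ on $S^2$ with the following properties.
\begin{enumerate}
\item[(i)] The geodesic flow is not ergodic. A smooth invariant torus divides
$S^*S^2$ into two open sets of measure $1/2$, exchanged by time reversal. Each is
an ergodic component with nonzero transverse Lyapunov exponents.
\item[(ii)] Every eigenvalue of $\Delta_g$ is simple, and the only isometry of $g$
is the identity.
\item[(iii)] $\Delta_g$ is quantum ergodic. That is, for every orthonormal
eigenbasis and every classical pseudodifferential operator $P$ of order zero,
\[
\lim_{\lambda\to\infty}\frac1{\mathcal N(\lambda)}\sum_{\lambda_j\le\lambda}
\Big|\langle P\phi_j,\phi_j\rangle-\int_{S^*S^2}p\,dL\Big|^2=0 .
\]
\end{enumerate}
\end{Theorem}

\begin{proof}
Take $g\in\mathcal G$ in the residual set of Lemma~\ref{simple}, which gives (ii).
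Lemma~\ref{family} and Corollary~\ref{halves} give (i). Proposition~\ref{QE} then
gives (iii).
\end{proof}

\begin{Remark}
By \cite[Theorem 3.6]{KB}, the flow is Bernoulli on each of the two components.
Theorem~\ref{main} concerns a subsequence of eigenfunctions of density one. It does
not decide whether quantum \emph{unique} ergodicity implies classical ergodicity.
We also make no claim for other closed surfaces or for real-analytic metrics.
\end{Remark}

\end{document}
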